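# The Hartman–Grobman theorem for semilinear parabolic equations and forced Navier–Stokes flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a semilinear parabolic equation in a Hilbert space whose principal part is self-adjoint with compact resolvent. We prove that, near a hyperbolic equilibrium, it is topologically conjugate to its linearization if and only if it has backward uniqueness. No spectral gap or nonresonance condition is needed. The linearization may be non-self-adjoint and the equilibrium may be a saddle. The theorem applies to every hyperbolic steady state of the forced two- and three-dimensional Navier–Stokes equations with no-slip walls. Near an arbitrary steady state, we show that the Navier–Stokes semiflow is conjugate to the product of its finite-dimensional reduced model and a linear contraction.

## 1. Introduction

Haller, Kaszás, Liu and Axås [1] construct fractional and mixed-mode spectral submanifolds (SSMs) by carrying the invariant graphs of a linear system through a linearizing conjugacy. Their main applications are PDEs, but their theory is finite-dimensional, and they ask for a general infinite-dimensional linearization theorem. For parabolic equations even continuous linearization is a problem. The time-$t$ maps are compact, so there is no backward flow, and the classical proofs of the Hartman–Grobman theorem fail.

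### Previous results

- Palis [2] and Pugh [3] proved the theorem for diffeomorphisms of Banach spaces. Hein and Prüss [4] treated semilinear hyperbolic evolution equations.
- Lu [5] and Bates and Lu [6] treated several one-dimensional parabolic equations, using growing spectral gaps.
- Liu, Lu and Shi [7] recently proved the theorem for the **unforced** Navier–Stokes equations on $\mathbb T^3$, at the **zero** solution, in $H^s$ with $s>7/2$. They use the Foias–Saut expansion and the transport structure of the equation. They also report there their results for two-dimensional semilinear equations, and for reaction–diffusion equations without derivative loss on tori of any dimension.
- Buza [8] and Buza and Haller [9] constructed slow SSMs and their foliations for PDEs. These give a semiconjugacy onto a reduced model, but no conjugacy of the full dynamics.

To my knowledge, no conjugacy theorem was known for general nontrivial Navier–Stokes steady states, or for three-dimensional flows with walls.

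### Setting

Let $X$ be an infinite-dimensional real Hilbert space. Let $A$ be a positive self-adjoint operator with compact inverse, orthonormal eigenvectors $e_j$, and eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. Write $X_s$ for the associated scale of spaces, with norms $\|u\|_s=\|A^su\|$. Fix $0\le\alpha<1$ and consider

$$\dot u+Au=F(u),\qquad F(0)=0,\tag{1}$$

where $F$ is $C^1$ from a neighbourhood of $0$ in $X$ into $X_{-\alpha}$. Solutions are mild solutions, continuous in $X$. We use the basic theory of [10]. The linearization $L=-A+DF(0)$ has compact resolvent and generates an analytic semigroup.

An equation has *backward uniqueness* in a set if any two solutions that stay in the set on $[0,T]$ and agree at time $T$ also agree at time $0$.

Two systems are *locally conjugate* if there is a homeomorphism $H$ between open neighbourhoods of their origins, in the norm topologies, with $H(0)=0$ and the following property. A curve $u(t)$, $0\le t\le T$, in the first neighbourhood solves the first system if and only if $H(u(t))$ solves the second.

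### New results

**Theorem 1.** *Suppose $L$ has no eigenvalue on the imaginary axis, and has $m$ eigenvalues with positive real part, counted with algebraic multiplicity. The following are equivalent.*

*(a) Equation (1) has backward uniqueness near $0$.*

*(b) Equation (1) is locally conjugate to $\dot u=Lu$.*

*(c) Equation (1) is locally conjugate to the diagonal system on $X$*
$$\dot x_j=x_j\quad(j\le m),\qquad \dot x_j=-\lambda_jx_j\quad(j>m).$$

Thus, under (a), the local phase portrait depends only on $A$ and $m$.

The second theorem needs no hyperbolicity. Fix $\beta>0$ such that no eigenvalue of $L$ has real part $-\beta$. Let $\Pi$ be the spectral projection for $\operatorname{Re}\lambda>-\beta$, and put $E=\Pi X$ and $E^s=(1-\Pi)X$. Then $\dim E<\infty$. Take a smooth cutoff $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and consider

$$\dot u=Lu+f_r(u),\qquad f_r(u)=\chi(\|u\|/r)\,\big(F(u)-DF(0)u\big).\tag{2}$$

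For small $r$, equation (2) has an invariant graph $W=\iota(E)$ over $E$, recalled in Section 5. This is a slow SSM, and it is a centre-unstable manifold when $\beta$ is small. The dynamics on $W$ is a flow $\theta_t$ on $E$, the *reduced model*.

**Theorem 2.** *Suppose $r$ is small and (2) has backward uniqueness. Then (1) is locally conjugate to $\theta_t\times e^{tL}$ on $E\times E^s$, by a conjugacy sending $\iota(p)$ to $(p,0)$.*

This is the parabolic version of Shoshitaishvili's reduction principle [11].

**Corollary 3.** *The backward uniqueness hypotheses hold in each of the following cases. So Theorem 2 applies at every equilibrium, and (b) and (c) hold at every hyperbolic one.*

1. *Any equation (1) with $\alpha\le1/2$.*
2. *The Navier–Stokes equations with no-slip conditions in a smooth bounded domain or periodic channel of dimension $2$ or $3$, in the $H^1$ topology, near any steady state $\bar u\in H^2$. The viscosity, stationary force and stationary wall velocity are arbitrary.*
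3. *The forced Navier–Stokes equations for mean-zero fields on $\mathbb T^d$, in $H^s$ with $s>d/2$, near any steady state in $H^s$.*

Item 1 includes all smooth systems $u_t=\Delta u+f(x,u,\nabla u)$ on closed manifolds of any dimension $d$, in $H^s$ with $s>d/2+1$. Item 3 contains the main theorem of [7]: when $m=0$, small balls in (c) give positively invariant neighbourhoods.

For SSMs, Theorem 1 gives a bijection between the germs at $0$ of locally invariant sets of the PDE and those of its linearization. In particular, every spectral subspace, including mixed-mode and resonant ones, continues to an invariant topological manifold of the PDE. So does every fractional invariant graph of the linear system. By Theorem 2, every local linearization of the reduced model extends to the full PDE.

The conjugacies are only continuous. Resonances exclude smooth ones in general, and I do not claim the smooth expansions of [1].

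### Method

We extend the semiflow from a small ball to a Hilbert cube, which it maps into norm-compact sets at positive times. Such sets can be moved very freely inside the cube (Section 2). This freedom replaces the missing backward flow. It lets us improve any approximate conjugacy while controlling both the map and its inverse (Section 3). Every correction has the form "identity plus compact", so the limit is also a homeomorphism in norm. Sections 4–6 reduce the PDE to this situation.

## 2. Moving compact sets in a cube

Let $Z=\bigoplus_{k\ge1}Z_k$ be a Hilbert sum of nonzero finite-dimensional spaces, with norm $\|\cdot\|$. For a sequence of blocks $y=(y_k)$ put $|y|^2=\sum4^{-k}\|y_k\|^2$, and define

$$Q=\{y:\|y_k\|\le1\ \ \forall k\},\qquad Q^\circ=\{y\in Z:\|y_k\|<1\ \ \forall k\}.$$

With the metric $|\cdot|$, the set $Q$ is compact and has the product topology. It is not contained in $Z$. The set $Q^\circ$ is open and convex in $Z$.

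Let $P$ be a compact metric space, $M=P\times Q$ and $M^\circ=P\times Q^\circ$. Norms, differences and segments $[x,x']$ of points in one fibre of $M$ refer to their $Q$-components.

Let $\mathcal R$ be the set of pairs $(x,x')$ in a common fibre with $x'-x\in Z$. Metrize it by the embedding $(x,x')\mapsto(x,x'-x)\in M\times Z$.

Let $\mathcal G$ be the group of homeomorphisms $h$ of $M$ that preserve each fibre and for which $x\mapsto hx-x$ is continuous from $M$ into $Z$. Each $h\in\mathcal G$ restricts to a homeomorphism of $P\times(Q\cap Z)$ **in the norm topology**. Let $\mathcal G_0$ be the subgroup with $h(M^\circ)=M^\circ$.

The next lemma is a version of Anderson's Z-set unknotting theorem [12], proved by Klee's graph trick [13]. We give a full proof because we need control in norm.

**Lemma 4.** *Let $D$ be a compact metric space and $D_0\subset D$ closed. Let $a,b:D\to M^\circ$ be injective and continuous into $P\times Z$. Suppose they have the same $P$-component and agree outside $D_0$. Let $\mathcal O\subset\mathcal R$ be an open set containing*
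$$\Sigma=\{(x,x'):\ x,x'\in[a(d),b(d)]\text{ for some }d\in D_0\}.$$
*Then there is $g\in\mathcal G_0$ with $ga=b$ such that $(x,gx)\in\mathcal O$ whenever $gx\ne x$.*

*Proof.* We may assume $D_0\neq\emptyset$. Since $\Sigma$ is compact, it suffices to find, for each $0<\eta<1$, a map $g\in\mathcal G_0$ with $ga=b$ such that

$$gx\ne x\ \Longrightarrow\ \operatorname{dist}\big((x,gx),\Sigma\big)=O(\eta),\tag{3}$$

with an absolute constant. For $I\subset\mathbb N$, let $\pi_I(p,y)=(p,(y_k)_{k\in I})$.

*Step 1. Suppose that, for some $I$, we have $\pi_Ia=\pi_Ib$ and this map is injective.*

The pair of $Z$-components of $a$ and $b$ is then a continuous function on the compact set $\pi_Ia(D)$. By Dugundji's theorem [14], it extends to a continuous map $(\tilde a,\tilde b):\pi_IM\to Z\times Z$ with values in the convex hull of its range. Put $\tilde v=\tilde b-\tilde a$. Then $\tilde v_k=0$ for $k\in I$. The points $\tilde a+s\tilde v$, $0\le s\le1$, form a norm-compact subset of $Q^\circ$, so all their blocks have norm at most some $r_*<1$.

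Make the following choices.

- A continuous $\zeta_0:\pi_IM\to[0,1]$ equal to $1$ on $\pi_Ia(D_0)$. Take its support so small that on it $(p,\tilde a)$ and $(p,\tilde b)$ are within $\eta$ of $a(d)$ and $b(d)$ in $P\times Z$, for some $d\in D_0$.
- A Lipschitz $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,(1+r_*)/2]$ and to $0$ on $[1,\infty)$.
- An integer $n$ with $\sum_{k>n}\|\tilde v_k\|^2\le\eta^2$ everywhere. Put $\eta'=\min(\eta,2^{-n-1}(1-r_*))$.

Starting from $x=(p,y)$, solve for $0\le s\le1$

$$\frac{dy_k}{ds}=\zeta\,\psi(\|y_k\|)\,\tilde v_k,\qquad \zeta=\zeta_0\cdot\Big(1-\frac{|y-\tilde a-s\tilde v|}{\eta'}\Big)_+ .$$

Here $\tilde a,\tilde v,\zeta_0$ are evaluated at $\pi_Ix$, which is constant along solutions. The right side is Lipschitz in $y$ for $|\cdot|$ and continuous in these parameters. Its $k$-th block vanishes when $\|y_k\|\ge1$. So the time-one map $g$ is a homeomorphism of $M$ preserving each of the conditions $\|y_k\|<1$ and $\|y_k\|=1$.

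The blocks of $gx-x$ are continuous in $x$. They are bounded in norm by those of $\tilde v$, whose tails are uniformly small. Hence $g\in\mathcal G_0$.

For $d\in D_0$, the curve $a(d)+s(b(d)-a(d))$ is a solution. For $d\notin D_0$, the vector $\tilde v$ vanishes at $\pi_Ia(d)$. Thus $ga=b$.

Suppose $gx\ne x$. Along the solution, let $s_0=\inf\{s:\zeta>0\}$ and $s_1=\int_0^1\zeta\,ds\le1-s_0$. Then $\zeta_0>0$, and the initial point satisfies $|y-\tilde a-s_0\tilde v|\le\eta$. Wherever $\zeta>0$, the choice of $\eta'$ gives $\psi(\|y_k\|)=1$ for all $k\le n$. So $\|gx-x-s_1\tilde v\|\le\eta$. This proves (3).

*Step 2. The general case.*

Let $\mu_k$ be the maximum of $\|y_k\|$ on $a(D)\cup b(D)$. By compactness $\mu_k\to0$. Put $\epsilon_k=(\mu_k+1/k)^{1/2}$. List the scalar coordinates of $y$, in orthonormal bases of the blocks, as $y^{(1)},y^{(2)},\dots$, and fix unit vectors $u_k\in Z_k$.

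Choose disjoint infinite sets $I_1,I_2\subset\mathbb N$ and a function $n(k)$ on $I=I_1\cup I_2$ such that:

- $\sum_{k\in I}\epsilon_k\le\eta$;
- the coordinate $y^{(n(k))}$ belongs to a block of index less than $k$;
- $n(k)$ takes every value infinitely often on each of $I_1$ and $I_2$.

Let $w$ fix $p$ and the blocks outside $I$, and set

$$(wy)_k=y_k+\epsilon_k\,y^{(n(k))}\,(1-\|y_k\|)_+\,u_k\qquad(k\in I).$$

For fixed earlier blocks, this map of $Z_k$ is the identity plus a contraction, and is the identity outside the open unit ball. So it is a homeomorphism of the closed ball preserving the interior. By induction on $k$, $w$ is a bijection of $M$. It lies in $\mathcal G_0$ and moves points by at most $\eta$ in norm.

On $a(D)\cup b(D)$ we have

$$\epsilon_k^{-1}\langle(wy)_k,u_k\rangle-y^{(n(k))}\to0\qquad(k\to\infty,\ k\in I).$$

Hence $\pi_{I_1}w$ and $\pi_{I_2}w$ are both injective on that set.

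Let $a':D\to M^\circ$ have the $I_1$-blocks of $wa$ and the other components of $wb$. Then $\|a'-wb\|\le4\eta$, and the three maps $wa,a',wb$ agree outside $D_0$. Step 1 with $I_1$ gives $g_1$ with $g_1wa=a'$. Step 1 with $I_2$ gives $g_2$ with $g_2a'=wb$. Put $g=w^{-1}g_2g_1w$, so that $ga=b$.

The maps $w^{\pm1}$ and $g_2$ move points by $O(\eta)$ in norm. Suppose $gx\ne x$. If $g_1$ moves $wx$, then (3) for $g_1$ gives (3) for $g$. Otherwise $g_2$ moves $wx$, and $(x,gx)$ is within $O(\eta)$ of $(b(d),b(d))$ for some $d\in D_0$. ∎

## 3. A conjugacy theorem on the cube

Let $S_t$ be a strongly continuous linear semigroup on $Z$ that preserves each $Z_k$ and satisfies $\|S_t|_{Z_k}\|\le e^{-kt}$. It acts blockwise on $Q$ as an injective continuous semiflow. The map $(t,y)\mapsto S_ty$ is continuous from $(0,\infty)\times Q$ into $Z$, with values in $Q^\circ$.

Let $\theta_t$ be a continuous flow on $P$, and put $\Psi_t=\theta_t\times S_t$.

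**Theorem 5.** *Let $\Phi_t$ be a semiflow on $M$ covering $\theta_t$ and preserving the zero section $P\times\{0\}$. Suppose that:*

*(C1) $(t,x)\mapsto\Phi_tx-\Psi_tx$ is continuous from $[0,\infty)\times M$ into $Z$;*

*(C2) each $\Phi_t$ is injective, and $\Phi_tM\subset M^\circ$ for $t>0$;*

*(C3) $\|\Phi_tx\|\le Ce^{-2\kappa t}$ for all $x$ and all $t\ge1$, with some $\kappa\in(0,1]$.*

*Then there is $h\in\mathcal G$, fixing the zero section, with $h\Phi_t=\Psi_th$ for all $t\ge0$.*

### Measuring the error

By (C1), the pairs $(\Phi_tx,\Phi_tx')$ and $(\Phi_tx,\Psi_tx')$ lie in $\mathcal R$ and depend continuously on $t\ge0$ and $(x,x')\in\mathcal R$. Applying an element of $\mathcal G$ to either entry of a pair is also continuous on $\mathcal R$. Define

$$\rho(x,x')=\sup_{t\ge0}e^{\kappa t}\|\Phi_tx-\Phi_tx'\|.$$

By (C3), $\rho$ is finite and continuous on $\mathcal R$. It satisfies the triangle inequality, and

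$$\rho(x,x')\ge\|x-x'\|,\qquad \rho(\Phi_tx,\Phi_tx')\le e^{-\kappa t}\rho(x,x').$$

Let $\mathcal G_*$ consist of the elements of $\mathcal G_0$ that fix the zero section. For $h\in\mathcal G_*$ define three functions on $\mathcal R$:

$$\begin{aligned}
\Delta_h(x,v)&=\|hx-v\|+\rho(x,h^{-1}v),\\
\omega_h(x,v)&=\sup_{t\ge0}\Delta_h(\Phi_tx,\Psi_tv),\\
\ell_h(v,v')&=\|v-v'\|+\max_{v_1,v_2\in[v,v']}\rho(h^{-1}v_1,h^{-1}v_2).
\end{aligned}$$

All three are continuous. For $\omega_h$, note that as $t\to\infty$ the pair $(\Phi_tx,\Psi_tv)$ tends uniformly to the diagonal of the zero section. This is a compact set on which $\Delta_h=0$.

The function $\omega_h$ does not increase under $\Phi_t\times\Psi_t$. The function $\ell_h$ does not increase on passing to a subsegment. Also $\Delta_h(x,v)\le\ell_h(hx,v)$. Finally put

$$\operatorname{err}(h)=\max_{x\in M}\omega_h(x,hx)<\infty .$$

This measures the failure of both $h$ and $h^{-1}$ to be conjugacies.

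**Lemma 6.** *For every $h\in\mathcal G_*$ and $\varepsilon>0$ there is $h'\in\mathcal G_*$ with $\operatorname{err}(h')\le12\varepsilon$ and*
$$\|h'x-hx\|\le\operatorname{err}(h)+2\varepsilon,\qquad\|h'^{-1}x-h^{-1}x\|\le\operatorname{err}(h)+2\varepsilon\qquad(x\in M).$$

*Proof.* We run a pull-back iteration for the time-$\delta$ maps. The corrections will be supported in very thin nested sets, and this controls the intermediate times as well.

The continuous function $\ell_h(h\Phi_tx,\Psi_thx)$ vanishes at $t=0$. So we can choose $\delta>0$ with

$$\ell_h(h\Phi_tx,\Psi_thx)<\varepsilon\qquad(x\in M,\ 0\le t\le\delta).\tag{4}$$

Put $\gamma=e^{-\kappa\delta}$, $h_0=h$, and $U_i=V_i=M$ for $i\le0$. We construct open sets $U_i\subset M$ and maps $g_i\in\mathcal G_0$, and set $V_i=h_iU_i$ and $h_{i+1}=g_ih_i$. For all $i\ge0$ and $t\in[0,\delta]$ we require:

**(i)** For $x\in\overline U_i$: $\ \Delta_{h_i}(\Phi_tx,\Psi_th_ix)<\varepsilon$ and $\omega_h(x,h_ix)<\operatorname{err}(h)+\varepsilon$.

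**(ii)** $\Phi_t\overline U_i\subset U_{i-1}$ and $\Phi_t^{-1}\overline U_i\subset U_{i-2}$. Likewise $\Psi_t\overline V_i\subset V_{i-1}$ and $\Psi_t^{-1}\overline V_i\subset V_{i-2}$.

**(iii)** $\Phi_\delta\overline U_{i-1}\subset U_i$ and $\Psi_\delta\overline V_{i-1}\subset V_i$.

**(iv)** $h_{i+1}\Phi_\delta=\Psi_\delta h_i$.

**(v)** $\ell_{h_i}(v,g_iv)<\gamma^i\varepsilon$ for all $v$, and $[v,g_iv]\subset V_i$ whenever $g_iv\ne v$.

By (iv) and the surjectivity of $\theta_\delta$, each $h_i$ fixes the zero section, and so lies in $\mathcal G_*$.

*The case $i=0$.* Condition (i) follows from (4), and (ii) and (iii) are trivial. For (iv) and (v), apply Lemma 4 with $D=D_0=M$, $a=h\Phi_\delta$, $b=\Psi_\delta h$ and $\mathcal O=\{\ell_h<\varepsilon\}$. Its hypotheses hold by (C1), (C2) and (4).

*Choice of $U_i$ for $i\ge1$.* By (iv) at stage $i-1$, we have $h_i\Phi_\delta=\Psi_\delta h_{i-1}$ and $h_i^{-1}\Psi_\delta=\Phi_\delta h_{i-1}^{-1}$. Since $\Psi_\delta$ maps segments to segments,

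$$\Delta_{h_i}(\Phi_\delta x,\Psi_\delta v)\le\gamma\,\Delta_{h_{i-1}}(x,v),\qquad \ell_{h_i}(\Psi_\delta v,\Psi_\delta v')\le\gamma\,\ell_{h_{i-1}}(v,v').\tag{5}$$

Let $K=\Phi_\delta\overline U_{i-1}$, so that $h_iK=\Psi_\delta\overline V_{i-1}$. We check (i) and (ii) with $K$ and $h_iK$ in place of $\overline U_i$ and $\overline V_i$.

Condition (i) follows from stage $i-1$, by (5) and the monotonicity of $\omega_h$. For (ii),

$$\Phi_tK=\Phi_\delta\Phi_t\overline U_{i-1}\subset\Phi_\delta U_{i-2}\subset U_{i-1}.$$

If $\Phi_tx=\Phi_\delta x'$ with $x'\in\overline U_{i-1}$, then injectivity gives $x=\Phi_{\delta-t}x'\in U_{i-2}$. The same two arguments apply to $\Psi$.

Since $M$ and $[0,\delta]$ are compact, each requirement in (i) and (ii) asks that $\overline U_i$ lie in a certain open set. For example, the second inclusion in (ii) asks it to avoid the compact set $\bigcup_{t\le\delta}\Phi_t(M\setminus U_{i-2})$. We have just shown that $K$ lies in all these open sets. So a small enough open neighbourhood $U_i$ of $K$ satisfies (i)–(iii).

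*Choice of $g_i$ for $i\ge1$.* Apply Lemma 4 with $D=M$ and

$$a=\Psi_\delta,\qquad b=\Psi_\delta g_{i-1},\qquad D_0=\overline{\{v:g_{i-1}v\ne v\}},$$
$$\mathcal O=\{(v,v')\in\mathcal R:\ [v,v']\subset V_i,\ \ \ell_{h_i}(v,v')<\gamma^i\varepsilon\}.$$

For $v\in D_0$ we have $[v,g_{i-1}v]\subset\overline V_{i-1}$. Hence $\Sigma\subset\mathcal O$, by (iii), (5) and the previous (v). The resulting $g_i$ satisfies (v). It also satisfies (iv), because

$$h_{i+1}\Phi_\delta=g_i\Psi_\delta h_{i-1}=\Psi_\delta g_{i-1}h_{i-1}=\Psi_\delta h_i .$$

This completes the construction.

*Short times.* By (v),

$$\|h_{i+1}x-h_ix\|<\gamma^i\varepsilon,\qquad\rho(h_{i+1}^{-1}v,h_i^{-1}v)<\gamma^i\varepsilon .\tag{6}$$

The first quantity vanishes unless $x\in U_i$, and the second vanishes unless $v\in V_i$. Both sequences of sets are decreasing, by (ii) with $t=0$.

Fix $j$, $x\in M$ and $t\in[0,\delta]$. Let $i$ be the largest index $\le j$ with $x\in U_i$. Then $\|h_jx-h_ix\|\le\varepsilon$. If $i<j$, then $x\notin U_{i+1}$, so $\Phi_tx\notin U_{i+3}$ by (ii). In all cases, therefore, $\|h_j\Phi_tx-h_i\Phi_tx\|\le3\varepsilon$. Combining these bounds with (i) gives

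$$\|h_jx-hx\|\le\operatorname{err}(h)+2\varepsilon,\qquad\|h_j\Phi_tx-\Psi_th_jx\|\le5\varepsilon.\tag{7}$$

For $v\in M$, take the largest $i\le j$ with $v\in V_i$, and apply (i) at $x=h_i^{-1}v$. The same argument gives

$$\rho(h_j^{-1}v,h^{-1}v)\le\operatorname{err}(h)+2\varepsilon,\qquad\rho(h_j^{-1}\Psi_tv,\Phi_th_j^{-1}v)\le5\varepsilon.\tag{8}$$

*All times.* Choose $j$ with $\gamma^j\le1-\gamma$. Write $t=n\delta+s$ with $0\le s\le\delta$. By (iv),

$$h_{j+n}\Phi_t=\Psi_{n\delta}h_j\Phi_s,\qquad h_{j+n}^{-1}\Psi_t=\Phi_{n\delta}h_j^{-1}\Psi_s .$$

By (7), the first map is within $5\varepsilon$ of $\Psi_th_j$ in norm. By (8), the second is within $5\varepsilon$ of $\Phi_th_j^{-1}$ in $\rho$. By (6), replacing $h_{j+n}$ with $h_j$ costs at most $\varepsilon$ in each. So $\operatorname{err}(h_j)\le12\varepsilon$, and $h'=h_j$ works. ∎

*Proof of Theorem 5.* Start from $h^{(0)}=\mathrm{id}$ and apply Lemma 6 repeatedly, with $\varepsilon=2^{-n}$ at step $n$. The errors of the resulting maps $h^{(n)}$ are summable. Hence $h^{(n)}-\mathrm{id}$ and $(h^{(n)})^{-1}-\mathrm{id}$ both converge in $C(M,Z)$. The limits of $h^{(n)}$ and $(h^{(n)})^{-1}$ are mutually inverse, so they define an element $h\in\mathcal G$ fixing the zero section. Since $\operatorname{err}(h^{(n)})\to0$, we have $h\Phi_t=\Psi_th$. ∎

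## 4. Contracting parabolic equations over a flow

In this section $A$ is an operator on a Hilbert space $Z$ with the properties listed in Section 1. Let $B:Z\to Z_{-\alpha}$ be bounded and linear, and suppose that $L_0=-A+B$ has its spectrum in the open left half-plane.

**Proposition 7.** *There is $\varepsilon_0>0$, depending only on $A,B,\alpha$, with the following property. Suppose that:*

- *$\theta_t$ is a continuous flow on a compact metric space $P$, with a fixed point $p_0$;*
- *$\tau:P\to[0,\infty]$ is continuous, $\tau(p_0)=\infty$, and $\tau(\theta_tp)=(\tau(p)-t)_+$ for $t\ge0$;*
- *for some $R>0$, the map $N:P\times\{\|y\|\le R\}\to Z_{-\alpha}$ is continuous and $\varepsilon_0$-Lipschitz in $y$, with $N(p,0)=0$;*
- *for each $p$, the equation*
$$\dot y=L_0y+N(\theta_tp,y)\tag{9}$$
*has backward uniqueness in $\{\|y\|\le R\}$ on every interval $[0,T]$ with $T\le\tau(p)$.*

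*Then, near $(p_0,0)$, the skew product (9) is locally conjugate both to $\theta_t\times e^{tL_0}$ and to $\theta_t\times e^{-tA}$. The conjugacies preserve $p$ and fix the zero section.*

*Proof.* It suffices to conjugate (9) to $\theta_t\times S_t$, where $S_t=e^{-t(A+c)}$, for every large $c$. Indeed, take $P$ to be a point and $N=0$. The same statement then conjugates both $e^{tL_0}$ and $e^{-tA}$ to $S_t$, since analytic semigroups are injective.

*Step 1. A common contracting norm.* There is $\kappa\in(0,1]$ with

$$\|e^{tL_0}\|_{Z\to Z}\le Ce^{-4\kappa t},\qquad\|e^{tL_0}\|_{Z_{-\alpha}\to Z}\le Ct^{-\alpha}e^{-4\kappa t}.$$

Call a linear equation *admissible* if it has the form

$$\dot y=L_0y-b(t)(B+c)y+G(t)y,$$

where $b(t)\in\{0,1\}$ is measurable and $G(t):Z\to Z_{-\alpha}$ is strongly measurable with norm at most $\varepsilon_0$. For a solution, put $\varphi(t)=\exp\big(3\kappa t+c\int_0^tb\big)\|y(t)\|$. Duhamel's formula for $e^{c\int_0^t b}y(t)$ gives

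$$\varphi(t)\le C\varphi(0)+C\int_0^t(t-s)^{-\alpha}e^{-\kappa(t-s)}\big(\varepsilon_0+\|B\|b(s)\big)\varphi(s)\,ds .$$

Fix $q>1/(1-\alpha)$. By Hölder's inequality,

$$\varphi(t)^q\le C_1\varphi(0)^q+C_1\int_0^t\big(\varepsilon_0^q+b(s)\big)\varphi(s)^q\,ds,$$

with $C_1$ independent of $c$ and $\varepsilon_0$. Choose $\varepsilon_0$ with $C_1\varepsilon_0^q\le q\kappa$, and take any $c\ge\max(1,C_1/q)$. Gronwall's inequality gives $\|y(t)\|\le C_1^{1/q}e^{-2\kappa t}\|y(0)\|$.

Define $\|y_0\|_*=\sup e^{2\kappa t}\|y(t)\|$, the supremum being over $t\ge0$ and all admissible equations with $y(0)=y_0$. This is an equivalent norm, and $\|\cdot\|_*\ge\|\cdot\|$. Admissible equations can be concatenated, so their solutions satisfy

$$\|y(t)\|_*\le e^{-2\kappa t}\|y(0)\|_* .\tag{10}$$

Taking $b=1$ and $G=0$ shows that (10) holds for $S_t$. It also holds for every solution of (9). To see this, take $b=0$ and $G(t)v=N(\theta_tp,y(t))\langle v,y(t)\rangle/\|y(t)\|^2$, with $G(t)=0$ when $y(t)=0$.

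*Step 2. The cube and the entrance time.* Let $Z_k$ be the spectral subspace of $A+c$ for the $k$-th interval $[n,n+1)$, $n\in\mathbb N$, that meets its spectrum. Then $\|S_t|_{Z_k}\|\le e^{-kt}$, and we are in the setting of Section 3.

Fix $0<r_0<\min(1,R)$ and let $\Omega=\{\|y\|_*\le r_0\}\subset Q^\circ$. This set is weakly compact in $Z$, hence closed in $Q$. By (10), it is forward invariant under both $S_t$ and (9).

For $y\in Q$ let $\sigma(y)=\inf\{t>0:S_ty\in\Omega\}<\infty$. For $t>0$, (10) gives

$$\sigma(y)<t\iff\|S_ty\|_*<r_0,\qquad\sigma(y)>t\iff\|S_ty\|_*>r_0 .$$

Both conditions are open in $y\in Q$. So $\sigma$ is continuous, and $y\mapsto S_{\sigma(y)}y\in\Omega$ is continuous in the topology of $Q$.

*Step 3. The Duhamel term.* Write the solution of (9) with initial value $y\in\Omega$ as $y(t)=S_ty+K_t(p,y)$. We claim that $K$ is continuous from $[0,\infty)\times P\times\Omega$ into $Z$, when $\Omega$ has the topology of $Q$.

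Let $(p_n,y_n)\to(p,y)$ and put $k_n(t)=\|K_t(p_n,y_n)-K_t(p,y)\|$. Duhamel's formula for $S_t$ gives

$$k_n(t)\le C\int_0^t(t-s)^{-\alpha}\big(k_n(s)+d_n(s)\big)\,ds,$$

where

$$d_n(s)=\|S_s(y_n-y)\|+\|N(\theta_sp_n,y(s))-N(\theta_sp,y(s))\|_{-\alpha}.$$

The functions $d_n$ are uniformly bounded and tend to $0$ for each $s>0$. By Hölder's and Gronwall's inequalities, $k_n\to0$ uniformly on bounded intervals. Since $K_t(p,y)$ is continuous in $t$, the claim follows.

*Step 4. Extension to the cube.* Let a point $(p,y)\in M$ follow (9) while $y\in\Omega$ and $\tau(p)>0$, and follow $S_t$ otherwise. Explicitly, given $t$, put

$$t_2=\min(t,\tau(p)),\qquad t_1=\min(\sigma(y),t_2).$$

The point follows $S$ on $[0,t_1]$, equation (9) on $[t_1,t_2]$, and $S$ on $[t_2,t]$. After time $t$, the numbers $\sigma$ and $\tau$ have become $(\sigma-t)_+$ and $(\tau-t)_+$. So this rule defines a semiflow

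$$\Phi_t(p,y)=\Big(\theta_tp,\ S_ty+S_{t-t_2}K_{t_2-t_1}\big(\theta_{t_1}p,\,S_{\sigma(y)}y\big)\Big).$$

The formula is valid because $t_1=\sigma(y)$ whenever $t_1<t_2$, and $K_0=0$.

The zero section is preserved, and (C1) follows from Steps 2 and 3. For $t>0$, the fibre component either equals $S_ty$ or lies in $\Omega$, so it lies in $Q^\circ$. At $t=1$ it is uniformly bounded in norm, so (10) gives (C3).

It remains to prove injectivity. Suppose the orbits of $(p,y)$ and $(p,y')$ meet at time $t$. They have the same $t_2$, and we may assume $t_1\le t_1'$. They meet at time $t_2$ because $S$ is injective. They then meet at time $t_1'$, by backward uniqueness for (9).

If $t_1<t_1'$, then $y(t_1)\in\Omega$, so $\|y(t_1')\|_*<r_0$ by (10). But $0<t_1'\le\sigma(y')$ gives $\|y'(t_1')\|_*\ge r_0$, a contradiction. Hence $t_1=t_1'$ and $S_{t_1}y=S_{t_1}y'$, so $y=y'$.

Theorem 5 now gives a conjugacy $h\in\mathcal G$ between $\Phi$ and $\theta\times S$. It is a norm homeomorphism between neighbourhoods of $(p_0,0)$ in $P\times Z$. Near that point, the orbits of $\Phi$ are exactly the solutions of (9). ∎

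## 5. Proofs of Theorems 1 and 2

Equation (2) agrees with (1) for $\|u\|\le r$. The global Lipschitz constant of $f_r:X\to X_{-\alpha}$ tends to $0$ with $r$. Let $T_t$ be the semiflow of (2). We use the standard Lyapunov–Perron theorem on invariant manifolds and foliations [15, Theorem 1.1], in the following form.

> For small $r$ the following hold.
>
> **(M)** There is a map $\iota:E\to X$ with $\iota(0)=0$ and $\Pi\iota(p)=p$, such that $(1-\Pi)\iota$ is $\frac12$-Lipschitz and $T_t\iota=\iota\theta_t$. Here $\theta_t$ is the flow of $\dot p=Lp+\Pi f_r(\iota(p))$.
>
> **(F)** Write $u\sim u'$ if $\sup_{t\ge0}e^{\beta t}\|T_tu-T_tu'\|<\infty$. The class of $u$ is $\{u+z+\xi(u,z):z\in E^s\}$, where $\xi:X\times E^s\to E$ is continuous, $\frac12$-Lipschitz in $z$, and zero at $z=0$.

This uses only the single fixed splitting at $\operatorname{Re}\lambda=-\beta$.

**Skew-product coordinates.** The relation $\iota(p)\sim u$ is equivalent to

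$$p=\Pi u+\xi\big(u,(1-\Pi)(\iota(p)-u)\big).$$

The right side is a $\frac14$-contraction in $p$. So there is a unique solution $p$, and it is continuous in $u$. Hence

$$J(p,z)=\iota(p)+z+\xi(\iota(p),z)$$

is a homeomorphism $E\times E^s\to X$. The semiflow preserves $\sim$, so $T_tJ(p,z)=J(\theta_tp,z(t))$, where

$$\dot z=Lz+N_1(\theta_tp,z),\qquad N_1(p,z)=(1-\Pi)\big[f_r(J(p,z))-f_r(\iota(p))\big].$$

The map $N_1$ is continuous and vanishes at $z=0$. Its Lipschitz constant in $z$ tends to $0$ with $r$. For bounded $z$ it vanishes when $p$ is large, because $\|\Pi J(p,z)\|\ge\|p\|-\|z\|/2$. So $\theta_t$ and $N_1$ extend continuously to the one-point compactification $P=E\cup\{\infty\}$, with $\infty$ fixed and $N_1(\infty,\cdot)=0$.

**Restoring a self-adjoint principal part.** The space $E^s$ need not be invariant under $A$. Choose $\dim E$ of the vectors $e_j$ whose images under $\Pi$ form a basis of $E$. Let $Z$ be the closed span of the remaining $e_j$, and let $\Lambda$ be the orthogonal projection onto $Z$.

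The map $\Lambda$ commutes with $A$. It restricts to isomorphisms $E^s\to Z$ and $(1-\Pi)X_{-\alpha}\to Z_{-\alpha}$, whose inverses we denote by $\Lambda^{-1}$. The variable $y=\Lambda z$ satisfies (9) with

$$B=\Lambda\,DF(0)\,\Lambda^{-1},\qquad N(p,y)=\Lambda N_1(p,\Lambda^{-1}y).$$

Here $L_0=-A+B$ is similar to $L|_{E^s}$, so its spectrum lies in the open left half-plane. It does not depend on $r$. For small $r$, therefore, $N$ is $\varepsilon_0$-Lipschitz in $y$.

**Proof of Theorem 2.** Apply Proposition 7 with $p_0=0$ and $\tau\equiv\infty$. For $p\in E$, backward uniqueness of (9) follows from that of (2). For $p=\infty$ it follows from analyticity of $e^{tL_0}$. Composing the resulting conjugacy with the changes of variables above proves the theorem. ∎

**Proof of Theorem 1.** We first show that (a) implies (c). Take $\beta$ so small that $E$ is the unstable subspace, so that $\dim E=m$. Choose an inner product on $E$ with $\langle Lp,p\rangle_E\ge2\mu|p|_E^2$, where $\mu>0$. For small $r$,

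$$\tfrac{d}{dt}|\theta_tp|_E\ge\mu|\theta_tp|_E .$$

So every nonzero orbit of $\theta$ in $E$ crosses each sphere about $0$ exactly once, transversally. The map $\theta_tp\mapsto e^tp$, for $|p|_E=1$ and $t\in\mathbb R$, extended by $0\mapsto0$, conjugates $\theta$ to $\dot p=p$.

Choose $r_1,R>0$ so small that, for $|p|_E\le r_1$ and $\|y\|\le R$, the point $J(p,\Lambda^{-1}y)$ lies both in the ball $\|u\|\le r$ and in the neighbourhood given by (a). Put

$$\tau(p)=\inf\{t\ge0:|\theta_tp|_E\ge r_1\},\qquad\tau(0)=\infty,\qquad\tau(\infty)=0 .$$

This function is continuous, and all hypotheses of Proposition 7 hold. So (1) is locally conjugate to the product of $\dot p=p$ on $\mathbb R^m$ and $e^{-tA}|_Z$.

The basis of $Z$ omits $m$ of the $e_j$. Identify it, preserving order, with $(e_j)_{j>m}$. This turns $A|_Z$ into a positive operator that differs from $\operatorname{diag}(\lambda_j)_{j>m}$ by an operator of finite rank. Proposition 7, with $P$ a point and $N=0$, removes this difference. This proves (c).

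The linear equation $\dot u=Lu$ satisfies (a), by analyticity. So it too is locally conjugate to the system in (c). Hence (b) and (c) are equivalent. Finally, (c) implies (a), because the diagonal system has backward uniqueness. ∎

## 6. Proof of Corollary 3

We use the theorem of Bardos and Tartar [16]; see also [17, Chapter III, §6].

> Let $A$ be positive definite and self-adjoint on a Hilbert space $\mathcal H$. Suppose that $w\in L^2(t_0,T;D(A))$, $\dot w\in L^2(t_0,T;\mathcal H)$, and
> $$\|\dot w+Aw\|_{\mathcal H}\le n(t)\,\|A^{1/2}w\|_{\mathcal H}\quad\text{with } n\in L^2(t_0,T).$$
> If $w(T)=0$, then $w\equiv0$.

It suffices to prove backward uniqueness for (2). Let $w=u-v$ be the difference of two of its solutions.

**Item 1.** If $\alpha\le1/2$, then $\|\dot w+Aw\|_{-1/2}\le C\|w\|$. Take $\mathcal H=X_{-1/2}$, so that $\|A^{1/2}w\|_{\mathcal H}=\|w\|$. Maximal $L^2$ regularity gives the required regularity of $w$, and the theorem applies.

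For the remaining items, let $A$ be the Stokes operator times the viscosity. Put $\mathcal B(u,v)=\mathbb P(u\cdot\nabla v)$, where $\mathbb P$ is the Leray projection. Perturbations of $\bar u$ satisfy (1) with

$$F(u)=-\mathcal B(\bar u,u)-\mathcal B(u,\bar u)-\mathcal B(u,u).$$

**Item 3.** Here $H^s$ is an algebra, and $\mathcal B(u,v)=\mathbb P\operatorname{div}(u\otimes v)$ maps $H^s\times H^s$ into $H^{s-1}$. So $\alpha=1/2$, and item 1 applies.

**Item 2.** Let $\mathcal H=L^2_\sigma$ and $X=D(A^{1/2})=H^1_{0,\sigma}$. We have

$$|\langle\mathcal B(u,v),\phi\rangle|\le\|u\|_{L^6}\|\nabla v\|_{L^2}\|\phi\|_{L^3},$$

and $D(A^{1/4})\subset L^3$. So $F$ is smooth from $X$ into $X_{-3/4}=D(A^{1/4})^*$, and we may take $\alpha=3/4$.

For $t>0$, solutions of (2) are continuous with values in $X_{1/4}=D(A^{3/4})\subset W^{1,3}$ [10, Chapter 3]. Hence $\dot u+Au$ is bounded in $L^2$ on $[t_0,T]$ for each $t_0>0$. By maximal regularity, $u,v\in L^2(t_0,T;D(A))$. The estimate

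$$\|\mathcal B(u,w)\|_{L^2}+\|\mathcal B(w,u)\|_{L^2}\le C\|u\|_{H^2}\|w\|_{H^1},$$

together with the Lipschitz continuity of the cutoff on $X$, gives

$$\|\dot w+Aw\|_{L^2}\le C\big(\|\bar u\|_{H^2}+\|u\|_{H^2}+\|v\|_{H^2}\big)\|w\|_{H^1}.$$

So $w(T)=0$ forces $w=0$ on $[t_0,T]$. Letting $t_0\to0$ finishes the proof. ∎
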